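# Associative torus fibrations and non-rigid associatives in compact $G_2$–manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed simply connected $7$–manifold is constructed on which, for all $G_2$–holonomy metrics in an open subset of the moduli space, the complement of a set of arbitrarily small volume is fibred by associative $3$–tori. This yields a fibration predicted by Acharya, away from its singular fibres. It also shows that associative submanifolds need not be rigid for a generic torsion-free $G_2$–structure.

## 1 Introduction

The deformations of a closed associative submanifold $P$ in a $G_2$–manifold $(Y,\phi)$ are governed by the Fueter operator
$$D_P\colon \Gamma(NP)\to\Gamma(NP),$$
which is elliptic and self-adjoint [McL98, §5]. Two conflicting expectations surround this operator.

1. Since its index vanishes, associative submanifolds should generically be isolated. There are theorems to this effect if $\phi$ varies in infinite-dimensional spaces of $G_2$–structures with torsion [Gay14; Joy18; DW19]. They leave open what happens at a generic point of the Teichmüller space $\mathscr T(Y)$ of *torsion-free* $G_2$–structures, when $Y$ is closed and the holonomy is $G_2$.

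2. Mirror symmetry requires associative submanifolds to move. By a Strominger–Yau–Zaslow argument, Acharya [Ach98] predicted that resolutions of Joyce's orbifolds $T^7/C_2^m$ are fibred by associative $3$–tori; see also [BDZ18].

For Calabi–Yau manifolds, much of the progress on the SYZ conjecture concerns its weak form, which asks for a fibration outside a set of small volume [Li22]. For associative tori even the weak form is obstructed: a flat associative torus has a $4$–dimensional space of obstructions. This article answers the question in (1) in the negative and proves the weak form of (2) for a class of Joyce's manifolds.

**Theorem 1.1.** *There are a closed simply connected $7$–manifold $Y$ with $b^2=16$ and $b^3=23$, torsion-free $G_2$–structures $(\phi_t)_{t\in(0,T)}$ with volume bounded away from zero, open neighbourhoods $\mathscr U_t\subset\mathscr T(Y)$ of $[\phi_t]$, and constants $c,T_1,T_2,\ldots>0$ such that every $\phi$ with $[\phi]\in\mathscr U_t$ has holonomy $G_2$ and the following properties.*

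1. *There are seven open subsets $W_\ell\subset Y$ with*
$$\operatorname{vol}(Y\setminus W_\ell)\le c\,t^{3/2},$$
*each of which is a smooth fibre bundle whose fibres are associative $3$–tori. The seven fibre classes are linearly independent in $H_3(Y,\mathbf R)$.*
2. *If $t<T_d$, then $Y$ contains a smooth $(4d+4)$–dimensional family of pairwise distinct closed embedded associative submanifolds.*

The fibrations in (1) also exist on Joyce's first example, for symmetric resolution parameters (Example 4.2). Singular fibres are not constructed, so the existence of a fibration of all of $Y$ remains open.

The method comes from Dwivedi, Platt, and Walpuski [DPW23, §3]. They reduce the perturbation of a Morse–Bott family of associative submanifolds to finding the zeros of a $1$–form on its parameter space, and they use symmetries to force isolated zeros. Here the symmetry reverses the sign of $\phi$ and the orientation of each torus, but acts trivially on the parameter space. The $1$–form then equals its own negative, and the whole family survives. Moreover, $Y$ is arranged so that this symmetry acts as $-1$ on $H^3(Y,\mathbf R)$. Consequently, no small torsion-free deformation breaks it.

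**Remark 1.2.** The following earlier work is closely related.

1. Closed associative submanifolds in closed manifolds with holonomy $G_2$ have been obtained as fixed-point sets [Joy00, §12.6], from rigid holomorphic curves [CHNP15, §5], from Morse–Bott families [DPW23], and by gluing [Ber22]. None of these constructions is known to produce a non-constant family.
2. Joyce [Joy00, §12.6] used involutions reversing the sign of $\phi$ to construct coassociative submanifolds.
3. Gayet and Witt [GW11] showed that associative submanifolds with coassociative boundary can have non-zero index. Proposition 3.4 rests on a similar effect.
4. Gutwein [Gut25] used a $\mathbf Z_2$–action to overcome the obstructions to constructing a $1$–parameter family of $G_2$–instantons over a generalised Kummer construction.

## 2 Symmetries of the generalised Kummer construction

**Definition 2.1.** Let $K$ be a finite group acting on a $7$–manifold, and let $\chi\colon K\to\{\pm1\}$ be a character. A $G_2$–structure $\phi$ is **$K$–symmetric** if $k^*\phi=\chi(k)\phi$ for every $k\in K$.

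The $G_2$–structures $\phi$ and $-\phi$ induce opposite orientations, the same metric, and the same $4$–form $\psi:=*_\phi\phi$. Therefore, if $\phi$ is $K$–symmetric, then $K$ acts by isometries and preserves $\psi$.

**Example 2.2.** Equip $T^7:=\mathbf R^7/\mathbf Z^7$ with
$$\phi_0:=dx_{123}-dx_{145}-dx_{167}-dx_{246}+dx_{257}-dx_{347}-dx_{356}.$$
Denote by $\mathscr L$ the set of these seven triples of indices. Any two of them have exactly one index in common. For $\ell\in\mathscr L$, let $\sigma_\ell$ be the linear map which negates $x_i$ for $i\in\ell$ and fixes the other coordinates. Then $\sigma_\ell^*\phi_0=-\phi_0$. Set
$$\Delta:=\{\pm1\}\cup\{\pm\sigma_\ell:\ell\in\mathscr L\}\quad\text{and}\quad \bar K:=\Delta\ltimes(\tfrac12\mathbf Z/\mathbf Z)^7 .$$
The group $\bar K$ is abelian. With $\chi$ the determinant of the linear part, $\phi_0$ is $\bar K$–symmetric.

**Definition 2.3.** A **diagonal orbifold** is a quotient $Y_0=T^7/\Gamma$ by a subgroup $\Gamma<\ker\chi<\bar K$ whose non-trivial elements have pairwise disjoint fixed-point sets. Denote the union of these sets by $\Sigma\subset T^7$ and the distance to $\Sigma$ by $r$.

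Every component of $\Sigma$ is a $3$–torus parallel to $\mathbf R^\ell$ for some $\ell\in\mathscr L$. The transverse singularity of $Y_0$ is $\mathbf R^{\ell^c}/\pm1$.

**Definition 2.4 (approximate resolution).** For every $\ell\in\mathscr L$ choose an index $i(\ell)\in\ell$. Write
$$\phi_0=\pm dx_\ell-\sum_{j\in\ell}dx_j\wedge\omega_j ,$$
where $(\omega_j)_{j\in\ell}$ is a hyperkähler triple on $\mathbf R^{\ell^c}$. Let $X_\ell$ be the blow-up of $\mathbf R^{\ell^c}/\pm1$ with respect to the complex structure belonging to $\omega_{i(\ell)}$, equipped with the Eguchi–Hanson triple of scale $t$.

Along every singular component parallel to $\mathbf R^\ell$, replace the transverse singularity by $X_\ell$. This yields a closed $7$–manifold $Y$. Interpolating between the model $G_2$–structures and $\phi_0$ at a fixed small distance from $\Sigma$ yields, for small $t$, a closed $G_2$–structure $\tilde\phi_t$ on $Y$ [Joy96; DPW23, §2]. It satisfies
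$$|\nabla^k(\tilde\phi_t-\phi_0)|\le c_k\,t^4r^{-4-k}\quad\text{on }\{r\ge t\}.\tag{2.5}$$

Every element of $\Delta$ maps each $\omega_j$ to $\pm\omega_j$. It therefore lifts to $X_\ell$ and acts on the Eguchi–Hanson triple with the same signs. Hence $\bar K$ acts on $Y$. The interpolation is performed with cut-off functions of $r$ and radial primitives, so $\tilde\phi_t$ is $\bar K$–symmetric.

**Theorem 2.6** (Joyce [Joy96]; Platt [Pla20, Corollary 4.31], as stated in [DPW23, §2]). *Let $\alpha\in(0,1/16)$. For every sufficiently small $t$ there is a torsion-free $G_2$–structure $\phi_t$ on $Y$, cohomologous to $\tilde\phi_t$, with*
$$\|t^{-3}(\phi_t-\tilde\phi_t)\|_{C^{1,\alpha}}\le c\,t^{3/2-\alpha}.$$
*The norm refers to the metric induced by $t^{-3}\tilde\phi_t$.*

**Remark 2.7.** The $G_2$–structure $\phi_t$ is $\bar K$–symmetric. Indeed, $\phi_t-\tilde\phi_t=\lim d\eta_j$, where $\eta_0=0$ and the Laplacian of $\eta_{j+1}$ is prescribed in terms of $d\eta_j$ and the approximate resolution. This recursion determines $d\eta_{j+1}$ uniquely. It commutes with diffeomorphisms and with a simultaneous change of sign of all the $3$–forms involved; cf. [Joy00, §12.6].

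Henceforth, $\alpha:=1/20$ and $\rho:=t^{3/4}$. The letter $c$ denotes constants independent of $t$. The next lemma moves the problem back to $T^7$.

**Lemma 2.8.** *Let $\Gamma<K<\bar K$ and let $t$ be small. There is a $C^\infty$–neighbourhood $\mathscr V_t$ of $\phi_t$ such that for every $K$–symmetric $\phi\in\mathscr V_t$ there is a $K$–symmetric $G_2$–structure $\phi^\flat$ on $T^7$ which agrees with the lift of $\phi$ on $\{r\ge\rho\}$ and satisfies*
$$\|\phi^\flat-\phi_0\|_{C^{1,\alpha}}\le c\,t^{1/5}\quad\text{and}\quad\|\phi^\flat-\phi_0\|_{C^{0,\alpha}}\le c\,t^{9/10}.$$

*Proof.* Set $e:=\phi_t-\phi_0$ on $\{r\ge\rho/2\}$. By (2.5) and Theorem 2.6, with respect to the flat metric,
$$|e|\le c(t^4\rho^{-4}+t^{3/2-\alpha}),\quad |\nabla e|\le c(t^4\rho^{-5}+t^{1/2-\alpha}),\quad[\nabla e]_\alpha\le c(t^4\rho^{-5-\alpha}+t^{1/2-2\alpha}).$$
Therefore,
$$|e|+\rho|\nabla e|+\rho^{1+\alpha}[\nabla e]_\alpha\le ct.$$
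Choose $\mathscr V_t$ so that $\phi-\phi_0$ satisfies this bound with $2c$ in place of $c$.

Let $\theta$ be a smooth function with $\theta=0$ on $[0,\frac12]$ and $\theta=1$ on $[1,\infty)$. Set
$$\phi^\flat:=\phi_0+\theta(r/\rho)(\phi-\phi_0).$$
Multiplication by $\theta(r/\rho)$ preserves the bound up to a constant. The two norms in question are thus at most $ct\rho^{-1-\alpha}=ct^{17/80}$ and $ct\rho^{-\alpha}=ct^{77/80}$. Since $r$ is $K$–invariant, $\phi^\flat$ is $K$–symmetric. ∎

A symmetry usually persists only along a proper submanifold of $\mathscr T(Y)$. The following criterion identifies the exceptions.

**Proposition 2.9.** *Let $\phi$ be a $K$–symmetric torsion-free $G_2$–structure on a closed $7$–manifold $Y$. Suppose that $K$ acts on $H^3(Y,\mathbf R)$ by $\chi$. For every $C^\infty$–neighbourhood $\mathscr V$ of $\phi$, the $K$–symmetric torsion-free $G_2$–structures in $\mathscr V$ represent every point of some neighbourhood of $[\phi]$ in $\mathscr T(Y)$.*

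*Proof.* Joyce's chart of $\mathscr T(Y)$ is the following [Joy00, §10.4]. For every small harmonic $3$–form $\xi$ there is a unique small coexact $2$–form $\eta$ such that
$$\phi_\xi:=\phi+\xi+d\eta$$
is torsion-free and $\pi_7(d^*\phi_\xi)=0$. Here all operators are those of $\phi$. Moreover, $\phi_\xi\to\phi$ in $C^\infty$ as $\xi\to0$, and $\xi\mapsto[\phi_\xi]$ is a homeomorphism onto a neighbourhood of $[\phi]$.

Since $K$ acts by isometries, the hypothesis gives $\chi(k)k^*\xi=\xi$. The operators $d^*$ and $\pi_7$ are the same for $\phi$ and $-\phi$. Therefore, $\chi(k)k^*\eta$ satisfies the conditions which characterise $\eta$, and $\phi_\xi$ is $K$–symmetric. ∎

## 3 Perturbing symmetric families of associative submanifolds

**Situation 3.1.** Let $P$ be a closed oriented Riemannian $3$–manifold. Let $U\to P$ be a fibre bundle whose vertical tangent bundle is identified with the pull-back of a Euclidean vector bundle $N\to P$ of rank $4$. Suppose that a finite group $G$ acts compatibly on these data, and that $g^*\mathrm{vol}_P=\chi(g)\mathrm{vol}_P$ for a character $\chi$.

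For a $G_2$–structure $\phi$ on $U$ and a section $u$ of $U$, define $F_\phi(u)\in\Gamma(N)$ by
$$\langle F_\phi(u),w\rangle\,\mathrm{vol}_P:=u^*(i_w\psi)\quad\text{for every }w\in\Gamma(N).$$

The image of $u$ is associative, for one of its orientations, if and only if $F_\phi(u)=0$ [HL82, Theorem IV.1.6].

The value of $F_\phi(u)$ at a point is linear in $\psi\circ u$ and polynomial in $\nabla u$. Fix a reference $G_2$–structure $\phi_0$ and set $E:=F_\phi-F_{\phi_0}$. For $\phi$ close to $\phi_0$, and uniformly for $u$ in a $C^{1,\alpha}$–bounded set of sections with values in a fixed compact subset,
$$\|E(u)\|_{C^{0,\alpha}}\le c\|\phi-\phi_0\|_{C^{0,\alpha}}\quad\text{and}\quad\|d_uE(w)\|_{C^{0,\alpha}}\le c\|\phi-\phi_0\|_{C^{1,\alpha}}\|w\|_{C^{1,\alpha}}.\tag{3.2}$$

**Lemma 3.3.** *If $\phi$ is $G$–symmetric, then $F_\phi(g\cdot u)=\chi(g)\,g\cdot F_\phi(u)$ for every $g\in G$.*

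*Proof.* Since $g\cdot u=g\circ u\circ g^{-1}$ and $g^*\psi=\psi$,
$$(g\cdot u)^*(i_{g\cdot w}\psi)=(g^{-1})^*\big(\langle F_\phi(u),w\rangle\mathrm{vol}_P\big)=\chi(g)\langle g\cdot F_\phi(u),g\cdot w\rangle\mathrm{vol}_P.\qquad∎$$

For a representation $V$ of $G$, denote by $V^G$ and $V^\chi$ the subspaces on which $G$ acts trivially and by $\chi$, respectively. By Lemma 3.3, invariant deformations lie in $\Gamma(N)^G$, whereas their obstructions lie in $\Gamma(N)^\chi$. If $\chi$ is non-trivial, then the equivariant index need not vanish.

**Proposition 3.4.** *Let $\phi_0$ be a $G$–symmetric torsion-free $G_2$–structure. Let $P$ be a closed embedded $G$–invariant associative submanifold, and let $U$ be a $G$–invariant tubular neighbourhood of $P$. Suppose that*
$$(\ker D_P)^\chi=0 .$$
*If $\phi$ is $G$–symmetric and sufficiently $C^{1,\alpha}$–close to $\phi_0$ on $U$, then $U$ contains a smooth family of pairwise distinct $G$–invariant $\phi$–associative graphs over $P$, parametrised by a ball in $(\ker D_P)^G$.*

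*Proof.* This is Situation 3.1 with $N=NP$. By [McL98, §5], $F_{\phi_0}(u)=D_Pu+Q(u)$ with $Q(0)=0$ and $d_0Q=0$.

By Lemma 3.3, $D_P$ interchanges $\Gamma(N)^G$ and $\Gamma(N)^\chi$. Since $D_P$ is self-adjoint, the cokernel of
$$D_P\colon C^{1,\alpha}\Gamma(N)^G\to C^{0,\alpha}\Gamma(N)^\chi$$
is $(\ker D_P)^\chi=0$. Let $R$ be the right inverse with image $L^2$–orthogonal to $(\ker D_P)^G$.

For $\xi\in(\ker D_P)^G$ and $v\in\operatorname{im}R$, the equation $F_\phi(\xi+v)=0$ is equivalent to
$$v=-R(Q+E)(\xi+v).$$
By (3.2), if $\xi$ and $\|\phi-\phi_0\|_{C^{1,\alpha}}$ are small, then the right-hand side is a contraction of a small ball. Its fixed point is smooth by elliptic regularity, and depends smoothly on $\xi$ by the implicit function theorem. The parameter $\xi$ is the orthogonal projection of $\xi+v$ to $\ker D_P$, so the graphs are pairwise distinct. ∎

For flat tori the argument can be carried out for the entire Morse–Bott family at once. Fix $\ell\in\mathscr L$ and write $T^7=T^3\times T^4$, so that $\sigma_\ell(x,y)=(-x,y)$.

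**Proposition 3.5.** *There are $\delta,c>0$ with the following property. Let $K<\bar K$ contain $\sigma_\ell$. Let $\phi$ be a $K$–symmetric $G_2$–structure on $T^7$ with $\|\phi-\phi_0\|_{C^{1,\alpha}}\le\delta$. Then there is a $K$–equivariant diffeomorphism*
$$\Phi(x,y)=(x,y+v_y(x))\quad\text{with}\quad|v|\le c\|\phi-\phi_0\|_{C^{0,\alpha}}$$
*such that $\Phi(T^3\times\{y\})$ is $\phi$–associative for every $y\in T^4$.*

*Proof.* Apply Situation 3.1 to $T^7\to T^3$. The form $\psi_0$ is the sum of the volume form of $T^4$ and three terms $\pm dx_a\wedge dx_b\wedge\omega_j$. Therefore, for $y\in T^4$ and $v\colon T^3\to\mathbf R^4$,
$$F_\phi(y+v)=Dv+Q(dv)+E(y+v)\quad\text{with}\quad D=\sum_{a\in\ell}J_a\partial_a .$$
Here $Q$ is homogeneous of degree three, and the $J_a$ are anti-commuting orthogonal complex structures on $\mathbf R^4$. Since $D^2=-\sum_a\partial_a^2$, the operator $D$ is an isomorphism from $C^{1,\alpha}$ to $C^{0,\alpha}$ on maps of mean zero. Denote the projection onto such maps by $(-)^\perp$.

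By (3.2) and Banach's fixed-point theorem, if $\delta$ is small, then
$$F_\phi(y+v)^\perp=0\tag{3.6}$$
has a unique solution $v_y$ of mean zero in a fixed small ball of $C^{1,\alpha}$. It satisfies
$$\|v_y\|_{C^{1,\alpha}}\le c\|\phi-\phi_0\|_{C^{0,\alpha}}.$$
By elliptic regularity and the implicit function theorem, $v_y(x)$ is smooth in $(x,y)$. What remains of the equation is the constant
$$f(y):=F_\phi(y+v_y)\in\mathbf R^4 .$$
This is the reduced $1$–form of [DPW23, §3].

By Lemma 3.3, every element of $K$ maps solutions of (3.6) to solutions. By uniqueness, $\Phi$ is $K$–equivariant. In particular, $\sigma_\ell$ fixes the section $y+v_y$. Now $\chi(\sigma_\ell)=-1$, and $\sigma_\ell$ acts trivially on constant sections of $N$. Lemma 3.3 therefore gives
$$f(y)=-f(y).$$
Hence $f=0$, and every $\Phi(T^3\times\{y\})$ is associative.

It remains to see that $\Phi$ is a diffeomorphism. Differentiate (3.6) with respect to $y$ in the direction of a unit vector $e$. The map $F_{\phi_0}$ is invariant under translations, so
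$$\big((D+dQ+dE)\,\partial_ev_y\big)^\perp=-(dE(e))^\perp.$$
By (3.2), $|\partial_ev_y|\le c\delta$. Therefore, for every $x$, the map $y\mapsto y+v_y(x)$ is a local diffeomorphism of $T^4$ homotopic to the identity, and thus a diffeomorphism. ∎

## 4 Examples

**Proposition 4.1.** *Let $Y$ be the resolution of a diagonal orbifold $T^7/\Gamma$ from Definition 2.4. Let $\ell\in\mathscr L$, and let $\Gamma<K<\bar K$ with $\sigma_\ell\in K$. If $t$ is small and $\phi\in\mathscr V_t$ is $K$–symmetric, then there is an open subset $W_\ell\subset Y$ with*
$$\operatorname{vol}(Y\setminus W_\ell)\le c\,t^{3/2}$$
*which is a smooth fibre bundle whose fibres are $\phi$–associative $3$–tori.*

*Proof.* The group $\Gamma$ acts on the base $T^4$. Denote the kernel of this action by $\Gamma_0$. A non-trivial linear part $-\sigma_m$ negates at least two coordinates of $T^4$. This has two consequences.

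- $\Gamma_0$ consists of translations along $T^3$.
- The set $Z\subset T^4$ of points fixed by some element of $\Gamma\setminus\Gamma_0$ is a finite union of subtori of codimension at least two, and it contains the projection of $\Sigma$.

Set $B:=\{y\in T^4:d(y,Z)>2\rho\}$.

Let $\Phi$ be obtained by applying Proposition 3.5 to the $G_2$–structure $\phi^\flat$ from Lemma 2.8. It moves points by at most $ct^{9/10}$, which is less than $\rho$ for small $t$. Therefore, $\Phi(T^3\times B)\subset\{r>\rho\}$, where $\phi^\flat=\phi$. Since $\Phi$ is $\Gamma$–equivariant and $\Gamma/\Gamma_0$ acts freely on $B$,
$$W_\ell:=\Phi(T^3\times B)/\Gamma\longrightarrow B/\Gamma$$
is a smooth fibre bundle. Its fibres are embedded $\phi$–associative tori $T^3/\Gamma_0$.

The set $\Phi(T^3\times B)$ contains every $(x,y)$ with $d(y,Z)>3\rho$. Its complement thus has flat volume $O(\rho^2)$. The metric of $\phi$ is uniformly equivalent to the flat metric on $\{r\ge t\}$, and the rest of $Y$ has volume $O(t^4)$. Since $\rho^2=t^{3/2}$, the estimate follows. ∎

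**Example 4.2.** By Remark 2.7, Proposition 4.1 applies to $\phi_t$ itself, with $K=\bar K$, for every diagonal orbifold and every $\ell\in\mathscr L$. In particular, it produces seven fibrations on Joyce's simply connected manifold with $b^2=12$ and $b^3=43$ [Joy96, II, Example 3].

To fill an open subset of $\mathscr T(Y)$, a more special orbifold is needed.

**Example 4.3.** Let $\Gamma\cong C_2^4$ be generated by
$$\begin{aligned}
\kappa_1(x)&:=(x_1+\tfrac12,\,x_2,\,x_3,\,-x_4,\,-x_5,\,-x_6,\,-x_7),\\
\kappa_2(x)&:=(x_1,\,x_2+\tfrac12,\,x_3,\,-x_4,\,-x_5,\,-x_6,\,-x_7),\\
\iota_1(x)&:=(x_1,\,-x_2,\,-x_3,\,x_4,\,x_5,\,-x_6,\,-x_7),\\
\iota_2(x)&:=(-x_1,\,x_2,\,\tfrac12-x_3,\,x_4,\,-x_5,\,x_6,\,-x_7).
\end{aligned}$$
Every non-trivial element shifts one of $x_1,x_2,x_3$ by $\frac12$, except for the four in the following table. Each of these fixes $16$ tori parallel to $\mathbf R^\ell$.

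| element | $\ell$ | $x_j\in\frac12\mathbf Z$ for $j=$ | $x_j\in\frac14+\frac12\mathbf Z$ for $j=$ | $i(\ell)$ |
|---|---|---|---|---|
| $\iota_1$ | $145$ | $2,3,6,7$ | none | $1$ |
| $\kappa_2\iota_1$ | $167$ | $3,4,5$ | $2$ | $1$ |
| $\iota_2$ | $246$ | $1,5,7$ | $3$ | $2$ |
| $\kappa_1\iota_2$ | $257$ | $4,6$ | $1,3$ | $2$ |

The four fixed-point sets are pairwise disjoint, so $Y_0=T^7/\Gamma$ is a diagonal orbifold. Let $Y$ be its resolution with the indices $i(\ell)$ in the last column. Set
$$K:=\Delta\ltimes\big((\tfrac12\mathbf Z/\mathbf Z)^3\times\{0\}\big).$$
This group contains $\Gamma$ and all seven $\sigma_\ell$.

**Proposition 4.4.** *In Example 4.3, $Y$ is simply connected, $b^2(Y)=16$, $b^3(Y)=23$, and $K$ acts on $H^3(Y,\mathbf R)$ by $\chi$.*

*Proof.* The group $\pi_1(Y)=\pi_1(Y_0)$ is the quotient of the crystallographic group covering $\Gamma$ by the subgroup generated by the elements with fixed points [Joy00, §12.1]. For each row of the table, this subgroup contains a lift of the given element and the unit translations in the directions $j\notin\ell$. The four elements generate $\Gamma$, and the four complements $\ell^c$ cover $\{1,\dots,7\}$. Hence $\pi_1(Y)$ is trivial.

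Within each row, a fixed torus is specified by two of the coordinates $x_1,x_2,x_3$ and two of the coordinates $x_4,\dots,x_7$. The latter two lie in $\frac12\mathbf Z/\mathbf Z$ and are unchanged by $K$. The four possible values of the former two are permuted transitively by $\Gamma$: use $\kappa_2$ and $\iota_2$ in the first two rows, and $\kappa_1$ and $\iota_1$ in the last two. Therefore, the singular set of $Y_0$ has $16$ components, and $K$ maps each of them to itself.

The stabiliser in $\Gamma$ of a fixed torus has order $4$. It is generated by the element in the table and $\kappa_i$, where $i=i(\ell)$. On the torus, $\kappa_i$ shifts $x_i$ by $\frac12$ and negates the other two coordinates. Thus each singular component $S$ has $H^1(S,\mathbf R)=\mathbf R\,dx_i$. Since $\kappa_i$ preserves $dx_i$ and $\phi_0$, it preserves $\omega_i$. It therefore acts holomorphically on $X_\ell$ and preserves the orientation of the exceptional sphere.

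Integration over the exceptional spheres yields $K$–equivariant exact sequences [Joy00, §12.1]
$$0\to H^k(Y_0,\mathbf R)\to H^k(Y,\mathbf R)\to\bigoplus_SH^{k-2}(S,\mathbf R)\to0 ,$$
where the action on the last term takes the orientations of the spheres into account. The linear parts of $\Gamma$ comprise $1$ and all seven $-\sigma_\ell$. Therefore, $H^2(Y_0,\mathbf R)=0$, and $H^3(Y_0,\mathbf R)$ has the basis $(dx_\ell)_{\ell\in\mathscr L}$. This gives the Betti numbers.

The group $K$ acts on each $dx_\ell$ by $\chi$. Each line $H^1(S,\mathbf R)$ is $K$–invariant. The component of $[\tilde\phi_t]$ in this line is non-zero, being $\pm dx_i$ times the area of the exceptional sphere. Since $k^*[\tilde\phi_t]=\chi(k)[\tilde\phi_t]$, the action on this line is by $\chi$ as well. Representations of $K$ are semisimple, so the assertion follows. ∎

Proposition 3.4 produces larger families on the same manifold.

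**Proposition 4.5.** *In Example 4.3, for every $d\in\mathbf N$ there is a $T_d>0$ such that if $t<T_d$ and $\phi\in\mathscr V_t$ is $K$–symmetric, then $Y$ contains a smooth $(4d+4)$–dimensional family of pairwise distinct closed embedded $\phi$–associative submanifolds.*

*Proof.* Write $T^7=S^1\times T^2\times A$ with coordinates $x_1$, $w=x_2+ix_3$, and $(z_1,z_2)=(x_4+ix_5,x_6+ix_7)$. Let $\wp$ be the Weierstrass function of $\mathbf Z+i\mathbf Z$, and let $\Lambda\subset\mathbf CP^1$ be the set of its four branch values. Choose a rational function $h$ of degree $d$ which is unramified over $\Lambda$ and satisfies $h(\Lambda)\cap\Lambda=\varnothing$. Then
$$C:=\{\wp(z_2)=h(\wp(z_1))\}\subset A$$
is a smooth curve. It is connected because it is ample.

The curve $C$ is invariant under the involutions $j_1$ and $j_2$ which negate $z_1$ and $z_2$, respectively. The quotient $C/\langle j_1,j_2\rangle$ is $\mathbf CP^1$. The double cover $C/\langle j_1j_2\rangle\to\mathbf CP^1$ is branched over the $4d+4$ points of $\Lambda\cup h^{-1}(\Lambda)$. Hence $C/\langle j_1j_2\rangle$ has genus $2d+1$.

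Choose $w$ with $4x_3\notin\mathbf Z$. The submanifold
$$P:=S^1\times\{w\}\times C$$
is $\phi_0$–associative, and it avoids $\Sigma$ by the table. It is invariant under the group $G<K$ generated by
$$\sigma_{145}=(-x_1,w,j_1),\quad\sigma_{167}=(-x_1,w,j_2),\quad\text{and}\quad x_1\mapsto x_1+\tfrac12 .$$

The kernel of $D_P$ consists of the holomorphic normal vector fields of $\{w\}\times C$ in $T^2\times A$, independent of $x_1$ [CHNP15, §5]. Thus
$$\ker D_P=\mathbf C\,\partial_w\oplus H^0(C,N_{C/A}).$$
The group $G$ acts trivially on $\partial_w$ and by $\chi$ on $dz_1\wedge dz_2$. Contraction with the latter identifies $H^0(C,N_{C/A})$ with $H^0(C,K_C)\otimes\chi$. Therefore,
$$(\ker D_P)^\chi\cong H^0(C,K_C)^G=H^0(\mathbf CP^1,K_{\mathbf CP^1})=0$$
and
$$(\ker D_P)^G\cong\mathbf C\oplus H^0(C,K_C)^\chi .$$
Since there are no $G$–invariant holomorphic $1$–forms, $H^0(C,K_C)^\chi$ consists of all the $j_1j_2$–invariant ones. It has complex dimension $2d+1$. Hence $\dim_{\mathbf R}(\ker D_P)^G=4d+4$.

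For small $t$, Lemma 2.8 and Proposition 3.4 provide a family of $G$–invariant $\phi$–associative graphs over $P$ of this dimension. Every element of $\Gamma\setminus\langle\kappa_1\rangle$ moves $w$, while $\kappa_1$ lies in $G$ and acts freely. If the tubular neighbourhood of $P$ is chosen small enough, then the graphs descend to pairwise distinct embedded copies of $P/\langle\kappa_1\rangle$ in $Y$. ∎

*Proof of Theorem 1.1.* Let $Y$ and $K$ be as in Example 4.3, and let $\phi_t$ be as in Theorem 2.6. By Remark 2.7 and Propositions 2.9 and 4.4, $[\phi_t]$ has an open neighbourhood $\mathscr U_t$ all of whose points are represented by $K$–symmetric elements of $\mathscr V_t$.

Since $Y$ is simply connected, these have holonomy $G_2$ [Joy00, Proposition 10.2.2]. Proposition 4.1 provides the fibrations in (1). The fibre of $W_\ell$ pairs non-trivially with $dx_m\in H^3(Y,\mathbf R)$ if and only if $m=\ell$, so the fibre classes are linearly independent. Proposition 4.5 proves (2). All of these properties are invariant under diffeomorphisms, and thus hold for every representative of $[\phi]$. ∎

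**Remark 4.6.** Nothing changes, apart from the constants, if $\mathbf Z^7$ is replaced by a rectangular lattice. Shrinking the three periods belonging to $\ell$ first, and choosing $t$ afterwards, makes the fibres of $W_\ell$ arbitrarily small relative to the base. This is the regime of the SYZ argument.

**Remark 4.7.** Theorem 1.1 is consistent with the proposals to count associative submanifolds in [Joy18; DW19], which allow perturbations with torsion. It shows that such perturbations cannot be avoided if transversality is required, even when the holonomy is $G_2$.
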